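\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The equichordal problem in hyperbolic and elliptic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all bodies with two equichordal points in hyperbolic and elliptic space of any dimension. In hyperbolic space there are none. In elliptic space, that is, on the sphere with chords of length at most $\pi/2$, they form one explicit family of quadrics. The argument treats all curvatures at once and contains a short proof of Rychlik's Euclidean theorem. We also strengthen that theorem: for every eccentricity, the two arcs which would have to form the boundary of the body cross exactly once, and transversally.
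\end{abstract}

\section{Introduction}

An interior point of a body is \emph{equichordal} if all chords through it have the same length. Fujiwara (1916) and Blaschke, Rothe and Weitzenb\"ock (1917) asked whether a plane convex body can have two such points. The question stood for eighty years, until Rychlik (1997) answered it in the negative.

The question makes sense in every geometry, and the answer depends on the geometry. Two equichordal points do occur in suitable normed planes (Petty and Crotty 1970) and on the sphere (Spaltenstein 1984). To our knowledge it has remained unknown whether they occur in hyperbolic space, and no classification is available in positive curvature.

In this article we settle the hyperbolic and the elliptic problem. We show that the radial function of a body with two equichordal points extends to a holomorphic function with bounded real part on an explicit slit domain. The chord condition prescribes this real part on a piece of the slit, and we show that the prescribed value is impossible apart from one exceptional case. We give two applications. The first excludes two equichordal points in all simply connected symmetric spaces of nonpositive curvature. The second determines how the Euclidean problem fails at every eccentricity.

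Section \ref{lit} reviews earlier work. Section \ref{theory} contains the framework, the assumptions and the main theorem. Section \ref{apps} gives the applications and Section \ref{concl} concludes. The proofs of the two theorems are in the appendix.

\section{The literature on equichordal points}\label{lit}

Early work derived properties of a hypothetical Euclidean example. It must be symmetric (Dirac 1952) and have a real-analytic boundary (Wirsing 1958). The common tool, which we also use, is to draw chords alternately through the two points. These chords approach the line through the points, so that the behaviour near that line determines the whole curve. Surveys are in Croft, Falconer and Guy (1991, \S A1) and Gardner (2006, Chapter 6).

The construction produces two analytic arcs, one from each end of the common chord, and the problem is to show that they do not fit together. When the points are close, the mismatch is exponentially small. Sch\"afke and Volkmer (1992) computed its asymptotics and deduced that at most finitely many eccentricities can occur. Rychlik (1997) excluded all of them in a 72-page paper, by studying the Riemann surfaces of a multivalued algebraic map. Rychlik (2012) discusses the search for a simple proof and explains why comparing Taylor coefficients cannot give one. In the hyperbolic plane, Alfonseca, Cordier and Florentin (2019) characterize the disc by one equichordal point together with a second condition, such as constant width.

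Our results go beyond this work in three respects. First, they cover negative curvature. Second, they show that the elliptic examples are rigid. Third, they give the sign of the Euclidean mismatch and the transversality of the crossing at all eccentricities, neither of which follows from the fact that the arcs are distinct. The Euclidean case of Theorem \ref{main} is Rychlik's theorem, and only its proof is new. We avoid multivalued maps by means of an inversion lemma from free probability (Biane 1997; Belinschi and Bercovici 2005).

\paragraph{Notation}
Let $M^n_\kappa$, $n\ge2$, be the simply connected space of constant curvature $\kappa\in\{-1,0,1\}$. The pair $(\sn t,\cs t)$ stands for $(\sinh t,\cosh t)$, $(t,1)$ or $(\sin t,\cos t)$, respectively, and $\ct=\cs/\sn$. Then
\begin{equation}\label{ct}
\ct^2u+\kappa=\frac1{\sn^2u},\qquad \Re\ct u=\frac{\sn(2\Re u)}{2|\sn u|^2}.
\end{equation}
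We write $\Pi=\{\Re z>0\}$, $\Sigma=[-i,i]$, $\Sigma^\circ=(-i,i)$ and $\Omega=(\mathbb C\cup\{\infty\})\setminus\Sigma$. On $\Omega$ put $C(z)=(1+z^{-2})^{-1/2}$, with $\Re C>0$, and $w(z)=z/C(z)$. Thus $w$ is odd and equals the principal root $\sqrt{1+z^2}$ on $\Pi$. Values on $\Sigma$ are always limits from $\Pi$. A superscript $+$ denotes holomorphic continuation from $\Pi$ across $\Sigma^\circ$.

\section{Theoretical section: two equichordal points in constant curvature}\label{theory}

\subsection{The general framework}

\begin{definition}
A point $x$ is an \emph{equichordal point} of a compact set $K$, with chord length $c$, if
\[K=\{\exp_x(te):|e|=1,\ 0\le t\le\rho_x(e)\}\]
for a continuous positive function $\rho_x$ with $\rho_x(e)+\rho_x(-e)=c$ for all unit vectors $e$.
\end{definition}

Convexity and smoothness are not required. Fix points $p,q$ at distance $b>0$, and put $k=\cs b$ and $s=\sn b$, so that $k^2+\kappa s^2=1$. We work in a totally geodesic plane through $p$ and $q$. The \emph{axis} is the geodesic through them, oriented from $q$ to $p$, and angles are measured from this direction.

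Let a point of the open upper half-plane have polar coordinates $(\theta,u)$ about $p$ and $(\theta',v)$ about $q$. Then
\begin{gather*}
\cs v=k\cs u-\kappa s\sn u\cos\theta,\qquad \sn v\cos\theta'=s\cs u+k\sn u\cos\theta,\\
\sn v\sin\theta'=\sn u\sin\theta .
\end{gather*}
These relations are linear in the variables
\[\xi=\cot\theta,\qquad \xi'=\cot\theta',\qquad P=\frac{\ct u}{\sin\theta},\qquad Q=\frac{\ct v}{\sin\theta'}.\]
Indeed, dividing by the last relation gives
\begin{equation}\label{rot}
\xi'=k\xi+sP,\quad Q=kP-\kappa s\xi,\qquad\text{equivalently}\qquad \xi=k\xi'-sQ,\quad P=kQ+\kappa s\xi'.
\end{equation}
In particular,
\begin{equation}\label{mono}
(1+k)(\xi'-\xi)=s(P+Q).
\end{equation}
Now move the pole along the axis from $p$ to $q$. The distance to our point changes at a rate equal to the cosine of the current polar angle. For $\xi,P>0$, and $b<\pi/2$ if $\kappa=1$, this gives
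\begin{equation}\label{var}
v-u=\int_0^bC(\xi\cs t+P\sn t)\,dt .
\end{equation}

For a chord length $c$, the \emph{chord map} is
\[B(\theta,u)=(\theta',c-v).\]
It passes to the other end of the chord of length $c$ through $q$, and then applies the half-turn which exchanges $p$ and $q$.

\subsection{Main assumptions}

\begin{assumption}\label{two}
The compact set $K\subset M^n_\kappa$ has two distinct equichordal points $p$ and $q$.
\end{assumption}

\begin{assumption}\label{short}
If $\kappa=1$, the chord lengths at $p$ and $q$ are at most $\pi/2$.
\end{assumption}

Assumption \ref{short} says that the chords remain shortest paths when antipodal points are identified. It is therefore the natural condition in elliptic space, and a body there which satisfies it lifts to the sphere. Some restriction is needed, since every interior point of a hemisphere is equichordal.

The chord on the axis passes through both points. So the two chord lengths have a common value $c$, and $b<c$. The following example shows that the assumptions can be met. In view of Spaltenstein (1984), we claim no novelty for the existence of such examples.

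\begin{example}\label{quadric}
For $p,q\in S^n$ with $0<b<\pi/2$, let
\[\varphi(X)=2\langle X,p\rangle\langle X,q\rangle-k,\qquad K_{p,q}=\{X\in S^n:\langle X,p\rangle>0,\ \varphi(X)\ge0\}.\]
This set is symmetric in $p$ and $q$. It is convex, because $\sqrt{\langle X,p\rangle\langle X,q\rangle}-\sqrt{k/2}\,|X|$ is concave where both inner products are positive. On a great circle $X=p\cos t+e\sin t$ we have
\begin{equation}\label{phi}
\varphi(X)=k\cos2t+\langle e,q\rangle\sin2t .
\end{equation}
Hence every chord through $p$, and likewise through $q$, has length $\pi/2$.
\end{example}

\subsection{The main result and intuition of the proof}

\begin{theorem}\label{main}
Let Assumptions \ref{two} and \ref{short} hold. Then $\kappa=1$, $c=\pi/2$ and $K=K_{p,q}$. In particular, no body in hyperbolic space has two equichordal points.
\end{theorem}

The proof has three steps. First, by \eqref{mono}, the iterates of the chord map approach the axis. The radial function about $p$, viewed as a function $u(\xi)$ for $\xi>0$, is therefore determined by its value on the axis. It can be obtained by starting from a circle and repeatedly pulling back under $B$.

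Second, each pull-back preserves the class of holomorphic functions on $\Omega$ with $0<\Re u<c$. This is the main observation. The reflection $u\mapsto c-u$ preserves the strip. Moving the pole from $q$ to $p$ decreases the real part, by \eqref{var}, because $\Re C>0$. Finally, the change from $\xi'$ to $\xi$ can be inverted on all of $\Pi$, so that no branch points arise.

Third, the chords through $p$ which are nearly perpendicular to the axis force $\Re u=c/2$ on a piece of $\Sigma$. This identity spreads along $\Sigma$ unless $\Im u$ becomes infinite. A function with values in a strip of width $c$ grows too slowly for that to happen, except when $\kappa=1$ and $c=\pi/2$. Hence $\Re u\equiv c/2$, which contradicts the value on the axis.

\section{Applications: symmetric spaces and the Euclidean problem}\label{apps}

\subsection{Symmetric spaces}

\begin{corollary}
No compact set in a simply connected Riemannian symmetric space of nonpositive curvature and dimension at least two has two equichordal points.
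\end{corollary}

\begin{proof}
Every geodesic lies in a complete totally geodesic surface of constant nonpositive curvature. This is a flat plane if the rank is at least two, and a real hyperbolic plane if the rank is one (Helgason 1978). Intersect the set with such a surface through the two points, rescale, and apply Theorem \ref{main}.
\end{proof}

\subsection{Transversality at every eccentricity}

Let $\kappa=0$ and $c=1$, so that $b\in(0,1)$ is the eccentricity. Let $A$ be the point of the axis at distance $1/2$ from the midpoint of $pq$, on the side of $p$. A \emph{zigzag} is a sequence $X_0,X_1,\dots$ such that each $X_jX_{j+1}$ is a unit segment, containing $q$ in its interior for even $j$ and $p$ for odd $j$. Let $\Gamma$ be the set of points $X_0$ in the open upper half-plane, with $\theta'<\pi/2$, which start a zigzag with $X_{2j}\to A$.

A symmetric body with equichordal points $p$ and $q$ would have $\Gamma$ as part of its boundary. Then $\Gamma$ would pass above $p$ at height $1/2$, and it would share an arc with its mirror image. Both requirements fail in a definite way.

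\begin{theorem}\label{trans}
For every $b\in(0,1)$ the set $\Gamma$ is an analytic arc with the following properties.
\begin{enumerate}
\item[(i)] It meets the perpendicular to the axis at $p$ exactly once, at a height strictly less than $1/2$.
\item[(ii)] It meets its mirror image in the perpendicular bisector of $pq$ exactly once, and the intersection is transversal.
\end{enumerate}
\end{theorem}

The proof counts the complex intersections of the two curves. The count is explicit at $b=1$, and we show that it cannot change as $b$ decreases.

\section{Conclusion}\label{concl}

We have classified the bodies with two equichordal points in hyperbolic and elliptic space, and sharpened the Euclidean theorem to a transversality statement. Two questions remain open here. The first concerns the sphere with $\pi/2<c<\pi$, where $\cot$ no longer maps the strip into $\Pi$ and our argument does not apply. The second is the analogue of Theorem \ref{trans} in nonzero curvature.

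\section*{References}
\begingroup\small\parindent0pt\parskip3pt
Alfonseca, M.~A., M. Cordier and D.~I. Florentin (2019). Uniqueness results for bodies of constant width in the hyperbolic plane. arXiv:1910.10248.

Belinschi, S.~T. and H. Bercovici (2005). Partially defined semigroups relative to multiplicative free convolution. \emph{Int. Math. Res. Not.} 2005, 65--101.

Biane, P. (1997). On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 705--718.

Blaschke, W., H. Rothe and R. Weitzenb\"ock (1917). Aufgabe 552. \emph{Arch. Math. Phys.} 27, 82.

Croft, H.~T., K.~J. Falconer and R.~K. Guy (1991). \emph{Unsolved Problems in Geometry}. Springer.

Dirac, G.~A. (1952). Ovals with equichordal points. \emph{J. London Math. Soc.} 27, 429--437.

Fujiwara, M. (1916). \"Uber die Mittelkurve zweier geschlossenen konvexen Kurven in Bezug auf einen Punkt. \emph{T\^ohoku Math. J.} 10, 99--103.

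Gardner, R.~J. (2006). \emph{Geometric Tomography}, 2nd ed. Cambridge University Press.

Helgason, S. (1978). \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}. Academic Press.

Petty, C.~M. and J.~M. Crotty (1970). Characterizations of spherical neighbourhoods. \emph{Canad. J. Math.} 22, 431--435.

Rychlik, M.~R. (1997). A complete solution to the equichordal point problem of Fujiwara, Blaschke, Rothe and Weizenb\"ock. \emph{Invent. Math.} 129, 141--212.

Rychlik, M.~R. (2012). Why is Helfenstein's claim about equichordal points false? \emph{New York J. Math.} 18, 499--521.

Sch\"afke, R. and H. Volkmer (1992). Asymptotic analysis of the equichordal problem. \emph{J. Reine Angew. Math.} 425, 9--60.

Spaltenstein, N. (1984). A family of curves with two equichordal points on a sphere. \emph{Amer. Math. Monthly} 91.

Wirsing, E. (1958). Zur Analytizit\"at von Doppelspeichenkurven. \emph{Arch. Math.} 9, 300--307.
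\par\endgroup

\appendix

\section{Functions with positive real part}

We use three classical facts.

\emph{Maximum principle.} An upper bound for a bounded harmonic function on $\Pi$ or $\Omega$ holds everywhere if it holds in the limit at all but finitely many boundary points.

\emph{Herglotz representation.} Suppose $Q$ is holomorphic on $\mathbb C\setminus\Sigma$, has $\Re Q>0$ on $\Pi$, takes imaginary values on $i\mathbb R\setminus\Sigma$, and equals $\beta z+O(1/z)$ at infinity. Then $Q(z)-\beta z=\int d\nu(t)/(z-it)$ for a finite positive measure $\nu$ on $[-1,1]$.

\emph{Schwarz's bound.} If $f$ is holomorphic on the unit disc, $0<\Re f<c$ and $f(0)$ is real, then $|\Im f(\zeta)|\le\frac c\pi\log\frac{1+|\zeta|}{1-|\zeta|}$.

The map $\zeta=1/(z+w(z))$ takes $\Omega$ conformally onto the disc. Write $z\in\Pi$ as $\sinh(x+iy)$ with $x>0$ and $|y|<\pi/2$. Then $|\zeta|=e^{-x}$, $\Re z=\sinh x\cos y\le|w(z)|\sinh x$, and $\frac{1+|\zeta|}{1-|\zeta|}\le1+2/\sinh x$. So every holomorphic $u$ on $\Omega$ with $0<\Re u<c$ and $u(\infty)$ real satisfies
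\begin{equation}\label{growth}
|\Im u(z)|\le\frac c\pi\log\Big(1+\frac{2|w(z)|}{\Re z}\Big),\qquad z\in\Pi .
\end{equation}

The next lemma is the inversion lemma of Biane (1997) and Belinschi and Bercovici (2005), rotated to $\Pi$. We include its proof.

\begin{lemma}\label{inv}
Let $\lambda>0$, let $\mu$ be a finite positive measure on $[-1,1]$, and put
\begin{equation}\label{Frep}
F(z)=\lambda z-\int\frac{d\mu(t)}{z-it},\qquad J(z)=\int\frac{d\mu(t)}{|z-it|^2},\qquad G=\{z\in\overline\Pi:J(z)\le\lambda\}.
\end{equation}
Then $F$ is a $2\lambda$-Lipschitz homeomorphism of $G$ onto $\overline\Pi$, and $|F(z)-\lambda z|\le(\lambda\|\mu\|)^{1/2}$ on $G$. Its inverse $g$ is holomorphic on $\Pi$ and satisfies $\Re g(\xi)\ge\Re\xi/\lambda$. If $z\in\Pi$ and $\Re F(z)\ge0$, then $z=g(F(z))$ and $F'(z)\ne0$.
\end{lemma}

\begin{proof}
The set $G$ is closed by Fatou's lemma, and Cauchy--Schwarz gives the bound on $F(z)-\lambda z$. For $z_1,z_2\in G$ put $f_j(t)=1/(z_j-it)$. Then
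\[F(z_1)-F(z_2)=(z_1-z_2)\Big(\lambda+\int f_1f_2\,d\mu\Big),\]
which gives the Lipschitz bound. If the bracket vanishes, then $\mu\neq0$ and
\[\int|f_1+\bar f_2|^2d\mu=J(z_1)+J(z_2)-2\lambda\le0 .\]
This forces $z_1=-\bar z_2$, that is, $z_1=z_2\in i\mathbb R$. So $F$ is injective on $G$ and $F'\ne0$ on $G\cap\Pi$.

Next, $\Re F(z)=(\lambda-J(z))\Re z$ on $G\cup\Pi$. Hence $F(G)\subset\overline\Pi$, and $G\cap F^{-1}(\Pi)=\{z\in\Pi:J(z)<\lambda\}$ is open and nonempty. Since $F$ is proper on $G$, the image of this set is open and closed in $\Pi$. Thus $F:G\to\overline\Pi$ is a proper continuous bijection. The remaining claims follow from the formula for $\Re F$.
\end{proof}

\section{Proofs from Section \ref{theory}}

In Lemmas \ref{transform}--\ref{balance} we assume $0<b<c$, and $c<\pi/2$ if $\kappa=1$. By \eqref{ct}, the function $\ct$ then maps the strip $0<\Re u<c$ into $\Pi$. For $a\in(0,c-b)$ put $a'=c-b-a$.

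Let $\mathcal U_a$ be the set of even holomorphic functions $u$ on $\Omega$ which are real on the real axis and satisfy $0<\Re u<c$ and $u(\infty)=a$. Such functions are also real on the rays $i\mathbb R\setminus\Sigma$. The \emph{graph} of $u$ is $\{(\theta,u(\cot\theta)):0<\theta<\pi/2\}$.

\subsection{Pulling back under the chord map}

\begin{lemma}\label{transform}
Let $\tilde u\in\mathcal U_{a'}$, and put $v=c-\tilde u$, $Q=w\ct v$ and $F(z)=kz-sQ(z)$. Then $F$ has the form \eqref{Frep} with $\lambda=\sn a/\sn(a+b)$. Let $g$ be its inverse and $P(\xi)=(g(\xi)-k\xi)/s$. There is a function $u=T\tilde u\in\mathcal U_a$ with $w\ct u=P$ on $\Pi$, and $B$ maps the graph of $u$ into the graph of $\tilde u$. For $\xi\in\Pi$,
\begin{gather}
\frac{w(\xi)^2}{\sn^2u(\xi)}=\frac{w(g(\xi))^2}{\sn^2v(g(\xi))},\label{sine}\\
u(\xi)+\tilde u(g(\xi))=c-\int_0^bC\big(\xi\cs t+P(\xi)\sn t\big)\,dt.\label{key}
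\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the form of $F$.} The function $\arg w+\arg\ct v$ is bounded and harmonic on $\Pi$, and each term has modulus less than $\pi/2$. The first term tends to $0$ on $\Sigma^\circ$, and the second tends to $0$ on the rays. The maximum principle gives $\Re Q>0$ on $\Pi$. Since $v(\infty)=a+b$, the Herglotz representation gives \eqref{Frep} with $\lambda=k-s\ct(a+b)=\sn a/\sn(a+b)$. Note that $1/\lambda=k+s\ct a>k$. So $\Re P>0$ on $\Pi$ by Lemma \ref{inv}.

\emph{Step 2: extension of $g$.} For $y>1$ we have $F(iy)=if(y)$, where
\begin{equation}\label{f}
f(y)=ky-s\sqrt{y^2-1}\,\ct v(iy)=\lambda y+\int\frac{d\mu(t)}{y-t}.
\end{equation}
This function is convex, tends to infinity, and has $f'(y)=\lambda-J(iy)$. Let $\eta>1$. If $\kappa\ge0$, then $k\le1$ and $f(\eta)<\eta$. If $\kappa=-1$, then $\coth v(ik)>1$ and $f(k)<k^2-s^2=1$. In both cases convexity gives $y>1$ with $f(y)=\eta$ and $f'(y)>0$. Thus $g(i\eta)=iy$, and $g$ continues across $i\eta$ as a local inverse of $F$.

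By reflection, $g$ extends to an odd holomorphic map of $\mathbb C\setminus\Sigma$ into itself. It is real on the real axis, and $g(\xi)=\xi/\lambda+O(1)$ at infinity. Therefore $h=P/w$ is even and holomorphic on $\Omega$, real on both axes, and $h(\infty)=\ct a$.

\emph{Step 3: $\Re h>0$.} By the definitions of $g$ and $P$, the numbers $\xi$, $\xi'=g(\xi)$, $P(\xi)$ and $Q(g(\xi))$ satisfy \eqref{rot}. Hence $P^2+\kappa\xi^2=Q(g)^2+\kappa g^2$. Adding $\kappa$ and using \eqref{ct}, we get
\begin{equation}\label{hid}
w^2(h^2+\kappa)=\frac{w(g)^2}{\sn^2v(g)}\ne0\qquad\text{on }\mathbb C\setminus\Sigma .
\end{equation}
We claim that $h>0$ on the rays. For $\kappa\ge0$ this follows from $P=kQ(g)+\kappa sg$. For $\kappa=-1$, \eqref{hid} gives $h^2>1$ on the rays, and $h(\infty)>0$.

Now apply the maximum principle to $\arg P-\arg w$ on $\Pi$. It tends to $0$ on the rays, and its limiting values on $\Sigma^\circ$ have modulus at most $\pi/2$. So $\Re h\ge0$ on $\Omega$, and the inequality is strict because $h(\infty)>0$.

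\emph{Step 4: definition of $u$.} For $\kappa=0$ the map $\ct$ is a conformal map of $\Pi$ onto itself. For $\kappa=1$ it maps $\{0<\Re u<\pi/2\}$ conformally onto $\Pi$. For $\kappa=-1$ it is a covering $\Pi\to\Pi\setminus\{1\}$, and $h$ omits $1$ by \eqref{hid}. Since $\Omega$ is simply connected, $h=\ct u$ for a unique lift $u$ with $u(\infty)=a$. It has $\Re u>0$. By uniqueness it is even and real on the real axis. Equation \eqref{hid} becomes \eqref{sine}.

For $\xi=\cot\theta>0$, \eqref{rot} shows that the point $(\theta,u(\xi))$ has $\xi'=g(\xi)>0$ and distance $v(g(\xi))$ from $q$. This proves the claim about graphs. With \eqref{var} it also proves \eqref{key} for $\xi>0$. For $\xi\in\Pi$ the argument of $C$ in \eqref{key} stays in $\Pi$, so \eqref{key} holds on $\Pi$ by analytic continuation. Taking real parts gives $\Re u<c$ on $\Pi$. Evenness and the maximum principle extend this to $\Omega$.
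\end{proof}

We record a consequence. Suppose $\xi\in\Sigma^\circ$ and $g(\xi)\in\Pi$, which is equivalent to $\Re h(\xi)>0$. Then $g$ continues across $\xi$ by Lemma \ref{inv}, and \eqref{hid} holds at $\xi$ by continuity. So $h$ and $u$ continue across $\xi$ as well, and \eqref{sine} persists.

The local part of the next lemma is standard; compare Theorem 1 of Rychlik (2012).

\begin{lemma}\label{invariant}
There are functions $u_a\in\mathcal U_a$, $0<a<c-b$, with $u_a=Tu_{a'}$ and the following property. Let $(\theta_j,r_j)$ be an orbit of $B$ with $0<\theta_0<\pi/2$, $0<r_j<c$ for all $j$, and $(\theta_{2j},r_{2j})\to(0,a)$. Then $r_0=u_a(\cot\theta_0)$.
\end{lemma}

\begin{proof}
The map $B$ is holomorphic near $(0,a)$ and $(0,a')$. We have $B(0,r)=(0,c-b-r)$, and $\partial\theta'/\partial\theta=\sn r/\sn(r+b)\in(0,1)$ at such points. So near $(0,a)$,
\[B^2(\theta,r)=\big(\theta H_1(\theta,r),\ r+\theta H_2(\theta,r)\big)\]
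with $H_1,H_2$ holomorphic and $|H_1|\le m<1$. On a smaller polydisc $V$, the first coordinate of $B^{2j}$ decays geometrically and the increments of the second are summable. Hence $B^{2j}\to(0,\Lambda)$ uniformly on $V$, where $\Lambda$ is holomorphic and $\Lambda(0,r)=r$. By the implicit function theorem, $\{\Lambda=a\}$ is a single graph over $\theta$ near $(0,a)$.

Let $u^N\in\mathcal U_a$ be the result of applying $T^{2N}$ to the constant $a$. These functions form a normal family on $\Omega$. Let $u_a$ be a subsequential limit, which again lies in $\mathcal U_a$. By equicontinuity at $\infty$, the point $(\theta,u^N(\cot\theta))$ lies in $V$ for all small $\theta>0$ and all $N$. Its image under $B^{2N}$ has second coordinate $a$. Letting $N\to\infty$ gives $\Lambda(\theta,u_a(\cot\theta))=a$. So near $(0,a)$ the graph of $u_a$ is the part of $\{\Lambda=a\}$ with $\theta>0$.

The map $B$ takes the graph of $Tu_{a'}$ into that of $u_{a'}$. Points of the former graph with small $\theta$ therefore have even iterates tending to $B(0,a')=(0,a)$. Thus $Tu_{a'}=u_a$ near $\infty$, and hence on $\Omega$.

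For the given orbit put $\xi_j=\cot\theta_j$. These numbers increase by \eqref{mono}, so all are positive. Let $a_j=a$ for even $j$ and $a_j=a'$ for odd $j$. We have $r_j=u_{a_j}(\xi_j)$ for large even $j$, because $\Lambda=a$ at these points. Suppose that this equality holds for $j+1$, and form $F$ and $g$ from $u_{a_{j+1}}$. Then $\xi_j=F(\xi_{j+1})$ by \eqref{rot}, so $\xi_{j+1}=g(\xi_j)$ by Lemma \ref{inv}. Using \eqref{rot} again gives $r_j=Tu_{a_{j+1}}(\xi_j)=u_{a_j}(\xi_j)$. Downward induction finishes the proof.
\end{proof}

\subsection{The real part on the slit}

\begin{lemma}\label{balance}
Let $a\ne c/2$. There is no open interval $I\subset(-1,1)$ such that $u_a$ continues across $iI$ with $\Re u_a^+=c/2$ on $iI$.
\end{lemma}

\begin{proof}
Write $u=u_a$, and take $F$, $g$, $h$, $v$, $Q$ from Lemma \ref{transform} with $\tilde u=u_{a'}$. Suppose that $I$ is a maximal such interval. If $I=(-1,1)$, then by evenness $\Re u$ tends to $c/2$ on both sides of $\Sigma^\circ$. The maximum principle gives $\Re u\equiv c/2$, contrary to $u(\infty)=a$.

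So $I$ has an endpoint $\eta_*\in(-1,1)$. Let $\eta\to\eta_*$ within $I$. The function $h$ is continuous on $\Sigma^\circ$, because $g$ is. Suppose that $\kappa=-1$, or that $\Im u(i\eta)$ is bounded along a subsequence. Then $h(i\eta_*)$ lies on the curve $\ct(c/2+i\mathbb R)$, which is compact when $\kappa=-1$. Hence $\Re h(i\eta_*)>0$, and $u$ continues across $i\eta_*$. The real-analytic function $\Re u^+(i\eta)$ then equals $c/2$ on both sides of $\eta_*$, contradicting maximality.

It remains to exclude the case where $\kappa\ge0$ and $|\Im u(i\eta)|\to\infty$. Abbreviate $u=u(i\eta)$, $z=g(i\eta)$, $v=v(z)$ and $w_0=\sqrt{1-\eta^2}$. By \eqref{ct} and \eqref{sine},
\[\Re z=\frac{s\,w_0\sn c}{2|\sn u|^2},\qquad |w(z)|=w_0\frac{|\sn v|}{|\sn u|}.\]
Applying \eqref{growth} to $u_{a'}$ at $z$ gives
\begin{equation}\label{vbound}
|\Im v|\le\frac c\pi\log\big(1+L|\sn u||\sn v|\big),\qquad L=\frac4{s\sn c}.
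\end{equation}
Suppose that $|\sn v|\ge\delta|\sn u|$ along a sequence, for some $\delta>0$. Then $|\sn v|\to\infty$ along it. For $\kappa=0$, \eqref{vbound} gives $|v|\le c+\frac c\pi\log(1+L|v|^2/\delta)$, which is impossible. For $\kappa=1$ it gives
\[|\sin v|\le e^{|\Im v|}\le(1+L|\sin v|^2/\delta)^{c/\pi},\]
which is impossible because $c<\pi/2$. Therefore $w(z)\to0$, and $z_*=g(i\eta_*)$ equals $i$ or $-i$.

For $\kappa=0$ this contradicts $z=i\eta+bw_0/u\to i\eta_*$. For $\kappa=1$, \eqref{sine} gives $Q(z)^2+w(z)^2=w_0^2/\sin^2u\to0$, so $Q(z)\to0$. By Lemma \ref{inv}, $Q=(kz-F)/s$ is Lipschitz on $G$. Hence $|Q(z)|=O(|z-z_*|)$, while $|w(z)|\ge|z-z_*|^{1/2}$. It follows that $\cot v=Q(z)/w(z)\to0$. But $0<\Re v<c$ implies
\[|\cot v|^2=\frac{\cos^2\Re v+\sinh^2\Im v}{\sin^2\Re v+\sinh^2\Im v}\ge\cos^2c>0 .\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
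Every point lies in a totally geodesic plane through $p$ and $q$, and the section of $K$ by such a plane satisfies both assumptions. So we may take $n=2$.

Put $\rho(\theta)=\rho_p(\theta)$ and $\tilde\rho(\theta)=\rho_q(\theta+\pi)$. The half-turn exchanging $p$ and $q$ takes $K$ to a body with the same equichordal points, and it exchanges $\rho$ and $\tilde\rho$. Hence $B$ maps the graph of $\rho$ over $(0,\pi)$ into that of $\tilde\rho$, and vice versa. With $a=\rho(0)$ and $a'=\tilde\rho(0)$ we have $a+a'=c-b$. After applying the half-turn if necessary, we may assume $a<c/2$.

The radial functions are bounded by some $R<c$. Along any orbit on these graphs, $P$ and $Q$ are at least $\ct R>0$. So $\theta_j\to0$ by \eqref{mono}. By continuity of $\rho$, the even iterates of every point $(\theta,\rho(\theta))$, $0<\theta<\pi$, tend to $(0,a)$. The same holds for $\tilde\rho$ and $a'$, and for the reflection of $K$ in the axis, which has the same $a$ and $a'$.

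\emph{Case 1: $\kappa\le0$, or $\kappa=1$ and $c<\pi/2$.} By Lemma \ref{invariant},
\[\rho(\pm\theta)=u_a(\cot\theta),\qquad \tilde\rho(\theta)=u_{a'}(\cot\theta),\qquad 0<\theta<\pi/2 .\]
Form $F$ and $g$ from $u_{a'}$. For $\theta$ near $\pi/2$, the boundary point $(\theta,\rho(\theta))$ has $\xi'>0$ by \eqref{mono}. So it satisfies $\xi=F(\xi')$. At $\theta=\pi/2$ this gives $g(0)=\xi'\in\Pi$. Thus $g$ and $u_a$ continue across $0$.

Since $\xi'$ depends continuously on $\theta$, we get $\xi'=g^+(\xi)$ for $\theta$ near $\pi/2$. Then \eqref{rot} gives $\rho(\theta)=u_a^+(\cot\theta)$. The same argument applies to $\rho(-\theta)$. The chord condition $\rho(-\theta)+\rho(\pi-\theta)=c$ now reads
\[u_a^+(\xi)+u_a^+(-\xi)=c\]
for small real $\xi$, and hence for small complex $\xi$. For imaginary $\xi$ the two terms are complex conjugates. So $\Re u_a^+=c/2$ on an interval of $\Sigma$, contradicting Lemma \ref{balance}.

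\emph{Case 2: $\kappa=1$ and $c=\pi/2$.} By \eqref{phi}, $\varphi$ takes opposite values at the two ends of any chord through $p$ or $q$. It is therefore constant along the even iterates of $B$. These tend to the boundary point with $\theta=0$, from either side of the axis. So $\varphi$ has the same value at all boundary points with $|\theta|<\pi$. This value is $0$, because both ends of the perpendicular chord at $p$ are among these points. By continuity $\varphi=0$ on $\partial K$. Finally, \eqref{phi} has exactly two zeros with $|t|<\pi/2$. So $K$ and $K_{p,q}$ have the same chords through $p$, and they coincide.
\end{proof}

\section{Proof of Theorem \ref{trans}}

\begin{proof}
Here $\kappa=0$, $c=k=1$, $s=b$ and $a=a'=(1-b)/2$. Write $u=u_a$, so that $u=Tu$ and
\[Q=\frac w{1-u},\qquad F(z)=z-bQ(z),\qquad u(\xi)=\frac{b\,w(\xi)}{g(\xi)-\xi},\qquad \lambda=\frac{1-b}{1+b}.\]
We add a subscript $b$ when the parameter varies. For $b=1$ put $u\equiv0$. Then $F=z-w$ has the form \eqref{Frep} with $\lambda=0$ and $\mu\ne0$.

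\emph{Step 1: reformulation.} By Lemma \ref{invariant}, applied to $B(X_0)$, each point of $\Gamma$ satisfies $v=1-u(\xi')$. Conversely, let a point with $\xi'>0$ satisfy this equation. Its forward orbit stays on the graph of $u$, and $\xi_j\to\infty$ by \eqref{mono}, so the point lies in $\Gamma$.

The pair $(z,z')=(\xi',-\xi)$ gives coordinates on the upper half-plane, in which the mirror reflection exchanges $z$ and $z'$. We have shown that $\Gamma$ is the analytic arc $z'=-F(z)$, $z>0$. Its intersections with its mirror image are the real solutions of
\begin{equation}\label{sys}
z+z'=bQ(z)=bQ(z'),\qquad (z,z')\in\Pi^2 .
\end{equation}
The function $F$ is negative for small $z>0$ and positive for large $z$. By Lemma \ref{inv} its only positive zero is $g(0)$. So $\Gamma$ meets the perpendicular at $p$ exactly once, at height $u^+(0)$. It suffices to prove that $\Re u<1/2$ on $\Sigma$ and that \eqref{sys} has exactly one solution, which is real and simple.

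\emph{Step 2: continuity in $b$.} The functions $u_b$ depend continuously on $b\in(0,1]$, locally uniformly on $\Omega$. For $b<1$ this follows from normality, since $\Lambda$ in Lemma \ref{invariant} is jointly holomorphic in $(\theta,r,b)$. At $b=1$ it follows from Harnack's inequality, since $u_b(\infty)\to0$. Hence $\mu_b$ is weakly continuous in $b$.

Let $b_j\to b$ with $b_j<1$, let $\xi_j\to\xi$ in $\overline\Pi$, and suppose that $z_j=g_{b_j}(\xi_j)$ has a finite limit $z$. Lower semicontinuity gives $J_b(z)\le\lambda_b$, which is impossible if $b=1$. So $z_j\to\infty$ whenever $b=1$.

If $b<1$, the $z_j$ are bounded by Lemma \ref{inv}. The set $\{t:|z_j-it|<\varepsilon\}$ contributes at most $\varepsilon\lambda_{b_j}$ to the integral in $F_{b_j}(z_j)$. So we may pass to the limit, and every limit point satisfies $F_b(z)=\xi$. Thus $g$ is jointly continuous on $(0,1)\times\overline\Pi$.

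\emph{Step 3: $g(\xi)\ne\xi$ on $\Sigma$.} Suppose that $g(\xi_0)=\xi_0\in\Sigma^\circ$. As $\xi\to\xi_0$ in $\Pi$ we have $u(\xi)\to\infty$. By connectedness of a half-disc, $\Im u(\xi)$ tends either to $+\infty$ or to $-\infty$. Since $g(\xi)\to\xi_0$, the quantity $\Im u(g(\xi))$ has the same limit. This contradicts \eqref{key}, whose right side stays bounded because $P(\xi)\to0$.

Suppose next that $g(i)=i$. Then $i+x\in G$ for $x>0$, and the Lipschitz bound gives $b|Q(i+x)|\le3x$. Hence $|1-u(i+x)|=|w/Q|\ge bx^{-1/2}/3$, contradicting \eqref{growth} as $x\to0$. The point $-i$ is symmetric.

Steps 2 and 3 show that $u_b(\xi)$ is jointly continuous on $(0,1]\times\overline\Pi$, with $u_b(\pm i)=0$. So $m(b)=\max_\Sigma\Re u_b$ is continuous and $m(1)=0$. Let $(b_*,1]$ be the largest interval in $(0,1]$ on which $m<1/2$. For $b$ in this interval, $Q$ is jointly continuous up to the boundary of $\Pi$. It has $\Re Q>0$ on $\Pi\cup\Sigma^\circ$, and $\Re Q=0$ on the rest of $i\mathbb R$.

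\emph{Step 4: solutions do not escape.} We claim that, for $b$ in a compact subinterval of $(b_*,1]$, the solutions of \eqref{sys} stay in a compact subset of $\Pi^2$. The system says $F(z)=-z'$ and $F(z')=-z$. The function $F(z)-\lambda z$ is uniformly bounded on $\overline\Pi$, and $\lambda$ is bounded away from $1$. So the solutions are bounded. Suppose that a sequence of solutions has a limit $(z,z')$ with $\Re z=0$.

If $z'\in\Pi$, then $b\Re Q(z)=\Re z'>0$, so $z\in\Sigma^\circ$. Also $\Re F(z')=0$, which is impossible for $b=1$. For $b<1$ it gives $z'=g(-z)$. Hence
\[\frac{b\,w(z)}{1-u(z)}=z+z'=g(-z)+z=\frac{b\,w(z)}{\overline{u(z)}}.\]
This says $\Re u(z)=1/2$, contrary to $m(b)<1/2$.

If $\Re z'=0$, then $\Re Q(z)=\Re Q(z')=0$. So $z=iy$ and $z'=-iy'$ with $|y|,|y'|\ge1$, and after conjugating we may take $y\ge1$. By \eqref{f} we have $0<f(y)<y$ for $y>1$, and $f(1)=1$. The equations $y'=f(y)$ and $y=f(y')$ then force $y=y'=1$. But near $(i,-i)$ the function $u$ is bounded, so solutions $(z_j,z_j')\in\Pi^2$ satisfy
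\[|z_j-i|^{1/2}+|z_j'+i|^{1/2}\le L'|z_j+z_j'|\le L'\big(|z_j-i|+|z_j'+i|\big)\]
for a constant $L'$. They cannot converge to $(i,-i)$. This proves the claim.

A compact analytic subset of $\Pi^2$ is finite. By the claim and homotopy invariance of the degree, the number of solutions counted with multiplicity is constant on $(b_*,1]$. For $b=1$ the system reads $z+z'=w(z)=w(z')$. Its only solution is $z=z'=1/\sqrt3$, where the Jacobian determinant is $-3/4$. So for every $b>b_*$ there is exactly one solution, and it is simple. The system is invariant under conjugation and under exchanging $z$ and $z'$. Hence this solution is real and has $z=z'$.

\emph{Step 5: $b_*=0$.} Otherwise $m(b_*)=1/2$, and the maximum is attained at some $\xi_0\in\Sigma^\circ$. Then $g_{b_*}(\pm\xi_0)\in\Pi$, and $F_{b_*}'\neq0$ at these points. For $b$ near $b_*$, the functions $g_b$ and $u_b$ therefore continue to fixed discs about $\pm\xi_0$. The continuations depend continuously on $b$, and $g_b^+$ takes values in a fixed compact subset of $\Pi$. Put
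\[\Delta_b(\xi)=u_b^+(\xi)+u_b^+(-\xi)-1,\]
which equals $2\Re u_b-1$ on $\Sigma^\circ$. We have $\Delta_{b_*}(\xi_0)=0$, and $\Delta_{b_*}\not\equiv0$ by Lemma \ref{balance}.

By Hurwitz's theorem, $\Delta_b$ has a zero $\xi_b$ which tends to $\xi_0$ as $b\downarrow b_*$. This zero is not on $\Sigma$, because $m(b)<1/2$. Choose $z=\pm\xi_b$ with $\Re z>0$, and put $z'=g_b^+(-z)$. Then $F_b(z')=-z$, and
\[z+z'=\frac{b\,w(z)}{u_b^+(-z)}=\frac{b\,w(z)}{1-u_b(z)}=bQ_b(z).\]
So $(z,z')$ solves \eqref{sys}. As $b\downarrow b_*$ we have $\Re z\to0$, while $\Re z'$ stays bounded away from $0$. Thus $z\ne z'$, contradicting Step 4.

Hence $b_*=0$. The bound $m(b)<1/2$ gives (i), and the unique simple real solution of \eqref{sys} gives (ii).
\end{proof}

\end{document}
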